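\documentclass[10pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\PP}{\mathbb{P}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Mixing of white noise]{Mixing of white noise without complete integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
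We study white noise solutions on the line of the Kawahara equation and, more generally, of every equation obtained from KdV by replacing its dispersion relation with an odd polynomial of degree at least five. We prove that these deterministic Hamiltonian flows are mixing of all orders and have absolutely continuous spectrum. Moreover, correlations of local observables decay at least as fast as the heat kernel, derivative by derivative, up to an arbitrarily small loss in the exponent.

No integrable structure is used. The mechanism is Galilean symmetry, combined with the fact that all fast waves travel in the same direction.
\end{abstract}

\maketitle

\section{Introduction}

The Kawahara equation
\begin{equation}\label{Kaw}
\tfrac{d}{dt}q=-q'''+\gamma q^{(5)}+6qq',\qquad \gamma\neq0,
\end{equation}
describes long waves in situations where the dispersion of the Korteweg--de Vries equation needs its next correction. Standard examples are magneto-acoustic waves and capillary-gravity waves near the critical Bond number \cite{HS,Kawahara}. Like KdV, it is Hamiltonian and conserves $\int q$ and $\int q^2$. Unlike KdV, it is not completely integrable: it has no higher symmetries and only finitely many local conservation laws \cite{Vasicek}. We treat it as one member of the family
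\begin{equation}\label{eq}
\tfrac{d}{dt}q=Aq+6qq',\qquad A=i\omega(-i\partial),
\end{equation}
where $\omega$ is any real odd polynomial of degree $n\geq5$.

Conservation of $\int q^2$ makes white noise a natural equilibrium state for all these equations. For KdV, its invariance was proved on the torus in \cite{Oh,QV} and on the line by Killip, Murphy, and Visan \cite{KMV}. The latter authors conjectured that the flow on the line is mixing, so that the infinite system returns to equilibrium without help from friction or noise. Zhang and Liu \cite{ZL} recently proved this conjecture, without a rate. Both the construction in \cite{KMV} and the proof in \cite{ZL} rest on the Lax operator; the latter follows its localized eigenfunctions as they escape to infinity.

Statistical mechanics, however, is meant to apply to systems that cannot be solved. One would therefore like to know whether mixing survives when integrability is destroyed. We show that it does, and in a quantitative form.

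\begin{maintheorem}
Equation \eqref{eq} generates a flow that preserves white noise on the line. This flow is mixing of all orders, and its spectrum is purely absolutely continuous on the orthogonal complement of the constants. For all local observables $f,g$, every integer $k\geq0$, and every $\delta>0$,
\[
\sup_{|x|\leq|t|}\Bigl|\partial_x^k\Cov\bigl(f(q(0)),\,g(q(t,\cdot+x))\bigr)\Bigr|\lesssim|t|^{-\frac{k+1}2+\delta}\qtq{for}|t|\geq1.
\]
\end{maintheorem}

Local observables are defined in subsection~\ref{S:white}. The flow is described in Theorem~\ref{T:flow}, and the remaining assertions are Theorem~\ref{T:decay} and Corollaries~\ref{C:ac} and~\ref{C:all}. No smallness or genericity is assumed. The hypothesis $n\geq5$ is used in Lemmas~\ref{L:bilinear} and~\ref{L:Kato}, so KdV itself is not covered.

We know of no earlier published mixing theorem for a translation-invariant nonlinear Hamiltonian PDE that is not completely integrable. The classical results concern harmonic systems \cite{LL} and finite nonlinear systems attached to a linear reservoir \cite{JP}. McKean \cite{McKean} studied the integrable $\sinh$-Gordon equation; see \cite[\S1.1]{ZL} regarding the status of that argument. The papers \cite{Bourgain,BS,FKV} construct invariant dynamics in infinite volume for other dispersive equations, but do not prove ergodicity in time.

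Our starting point is the Galilean symmetry of \eqref{eq}:
\begin{equation}\label{boost}
q^\lambda(t,x):=q(t,x+6\lambda t)+\lambda.
\end{equation}
A small boost becomes a large translation at late times, and white noise is mixing under translations. The idea of exploiting this comes from quantum statistical mechanics; see Narnhofer--Thirring \cite{NT} and J\"akel--Narnhofer--Wreszinski \cite{JNW}. As explained in \cite{JNW}, it yields conclusions for boost-invariant states, or after averaging over boosts. White noise is not boost-invariant. On the line, its boosts are mutually singular.

We will prove that observations made in a space-time box of size $T$ can barely detect a boost that is much smaller than $T^{-1/2}$. Such boosts displace an observation at time $T$ by almost $T^{1/2}$, so the correlation function must be nearly constant on that length scale. Spatial independence of white noise then forces it to be small.

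If \eqref{eq} had finite speed of propagation, this insensitivity would be evident, because the observations would depend on a piece of white noise of length $O(T)$. Instead, waves of frequency $N$ reach the box from distance $N^{n-1}T$. Their effect is only polynomially small, and in the absence of integrability it may be amplified exponentially in time. Thus stability estimates cannot be expected to confine the relevant data to a region of polynomial size.

We never attempt to do so. All fast waves move in one direction, say to the left. Hence the box is almost independent of the far left at time $-T$, and also of the far right at time $+T$. The response to a boost is a covariance with the total mass $\int q$. As mass is conserved, we may measure its left half at time $-T$ and its right half at time $+T$. Both infinite tails then drop out. The price is the flux of mass through the origin, and we control this by applying the same identity to the flux itself. Differentiating in a density and rerouting a height increment are familiar devices in stationary growth models \cite{BCS,EJS}, where the necessary causal structure is built into the model.

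The paper is arranged as follows. Section~\ref{S:torus} introduces a mollified equation on a large torus. Section~\ref{S:line} removes both cutoffs and constructs the flow. There we combine normal forms and increment estimates, in the spirit of \cite{BIT,Gubinelli}, with the uniqueness argument of Yudovich \cite{Yudovich}, carried out in $L^2(d\PP)$ rather than $L^2(dx)$. Section~\ref{S:onesided} proves one-sided propagation using Kato's exponential weights \cite{Kato}. Section~\ref{S:boost}, which is the core of the paper, bounds the response to a boost. Mixing is deduced in Section~\ref{S:mixing}.

\section{Notation and preliminaries}

We write $X\lesssim Y$ if $X\leq CY$; all constants may depend on $\omega$. We set $\langle x\rangle=(1+x^2)^{1/2}$ and $\tau_yq=q(\cdot+y)$. The pairing $\langle\cdot,\cdot\rangle$ is always taken over $\R$, even when one factor is periodic.

The substitution $q\mapsto-q(t,-x)$ reverses the sign of $\omega$, so we assume that its leading coefficient is positive. The substitution
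\begin{equation}\label{reversal}
q(t,x)\mapsto q(-t,-x)
\end{equation}
is a symmetry of \eqref{eq}.

\subsection{White noise and local observables}\label{S:white}
Let $W$ be the separable Hilbert space with norm $\|\langle x\rangle^{-1}q\|_{H^{-1}(\R)}$. White noise is the centered Gaussian element of $W$ satisfying $\E\langle q,\varphi\rangle^2=\|\varphi\|_{L^2}^2$; we call its law $\mu$. White noise on $\R/L\Z$, regarded as a periodic element of $W$, converges in law to $\mu$ as $L\to\infty$. All moments of its $W$ norm are bounded uniformly for $L\geq1$.

A \emph{local observable} is a function
\[
f(q)=F\bigl(\langle q,\varphi_1\rangle,\dots,\langle q,\varphi_j\rangle\bigr),\qquad\varphi_i\in C_c^\infty(\R),
\]
where $F$ is real and smooth, and it and its derivatives have polynomial growth. These functions are dense in $L^2(d\mu)$, and the bounded ones determine measures on $W$. The class is closed under the commuting operations
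\[
\tau_yf:=f\circ\tau_y,\qquad Df:=\partial_y\tau_yf\big|_{y=0},\qquad (Bf)(q):=\partial_\lambda f(q+\lambda)\big|_{\lambda=0}.
\]
Under $\mu$, the variables $f$ and $\tau_yf$ are independent for $|y|$ large. Consequently, translations are ergodic and
\begin{equation}\label{static}
\Var_\mu\Bigl(\int h(y)\,\tau_yf\,dy\Bigr)\lesssim_f\|h\|_{L^2}^2.
\end{equation}

\subsection{Homogeneous fields}
We call a random field \emph{homogeneous} if its law is invariant under spatial translations. The symbol $\|\cdot\|_p$ denotes the $L^p(d\PP)$ norm. For a smooth homogeneous field $u$, we abbreviate $\|u\|_p=\|u(0)\|_p$.

For $N\in2^\Z$, let $P_N$ be the usual Littlewood--Paley projection, with smooth even symbol supported where $N/2\leq|\xi|\leq2N$, and let $u_N=P_Nu$. If $q$ is white noise on the line or on any torus, then Gaussianity gives
\begin{equation}\label{gauss}
\|m(-i\partial)q_N\|_p\lesssim\sqrt p\,N^{1/2}\sup_{N/2\leq|\xi|\leq2N}|m(\xi)|\qtq{for}p\geq2.
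\end{equation}

By Minkowski's and H\"older's inequalities, linear and bilinear Fourier multipliers are bounded in the norms $\|\cdot\|_p$ by the $L^1$ norm of their kernels. By the spectral theorem, a linear multiplier is bounded in $\|\cdot\|_2$ by the supremum of its symbol; in particular, $\|e^{tA}u_N\|_2=\|u_N\|_2$. Using also $\|\check m\|_{L^1}^2\lesssim\|m\|_{L^2}\|m'\|_{L^2}$, we find that for $0\leq r\leq\sigma\leq1$,
\begin{equation}\label{loss}
\|e^{rA}\partial P_Nu\|_p\lesssim N\Lambda_p(N,\sigma)\|u\|_p,\qquad
\Lambda_p(N,\sigma):=\begin{cases}1,&p=2,\\(1+\sigma N^n)^{1/2},&p>2.\end{cases}
\end{equation}

Given dyadic numbers $N_0,N_1,N_2$, we write
\[
N=\max\{N_0,N_1,N_2\},\qquad\Pi=N_0N_1N_2,\qquad d=n-3\geq2.
\]

\begin{lemma}\label{L:resonance}
Let $\phi\in C_c^\infty(\R\setminus\{0\})$ equal $1$ where $\frac12\leq|\xi|\leq2$. There is $N_*\geq1$ such that, for $N\geq N_*$, the bilinear multiplier with symbol
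\[
\frac{\phi((\xi_1+\xi_2)/N_0)\,\phi(\xi_1/N_1)\,\phi(\xi_2/N_2)}{\omega(\xi_1+\xi_2)-\omega(\xi_1)-\omega(\xi_2)}
\]
has a kernel of $L^1(\R^2)$ norm $O(\Pi^{-1}N^{-d})$.
\end{lemma}

\begin{proof}
As $\omega$ is odd, the denominator equals $\xi_1\xi_2(\xi_1+\xi_2)Q$ for a polynomial $Q$ of degree $d$. The leading part of $Q$ is even and is symmetric in $\xi_1$, $\xi_2$, and $-\xi_1-\xi_2$. By the binomial theorem, it is positive at nonzero points with $\xi_1,\xi_2\geq0$. Hence it is positive on all of $\R^2\setminus\{0\}$.

The numerator is supported where $|(\xi_1,\xi_2)|\approx N$. For $N$ large, $1/Q$ smoothly truncated to this region has a kernel of $L^1$ norm $O(N^{-d})$. Each of the three remaining factors $\phi(\xi/N_j)/\xi$ is the Fourier transform of a measure of total variation $O(N_j^{-1})$.
\end{proof}

\section{Invariance of white noise under the mollified flow on the torus}\label{S:torus}

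For $0<\eps\leq1$, let $S=S_\eps=e^{\eps^2\partial^2}$. We approximate \eqref{eq} by
\begin{equation}\label{moll}
\tfrac{d}{dt}q=Aq+3\partial S\bigl[(Sq)^2\bigr]\qtq{on}\R/L\Z,\quad L\geq1.
\end{equation}
A Gaussian mollifier is chosen because it is compatible with exponential weights. This equation is invariant under translations and under \eqref{reversal}, and it conserves the mass $M=\int_{\R/L\Z}q$. Galilean symmetry is lost, but it will return in the limit.

\begin{proposition}\label{P:torus}
Equation \eqref{moll} is globally well-posed in $H^{-1}(\R/L\Z)$. For each $\lambda\in\R$, it preserves the law of $\lambda$ plus white noise.
\end{proposition}

\begin{proof}
The nonlinearity is locally Lipschitz from $H^{-1}$ into every Sobolev space. Writing $q=e^{tA}q(0)+v$ and using $\int(Sq)'(Sq)^2=0$ over a period, we have
\[
\tfrac{d}{dt}\|v\|_{L^2}^2=6\int_{\R/L\Z}\bigl(Se^{tA}q(0)\bigr)'(Sq)^2\,dx\lesssim_{\eps,L,q(0)}1+\|v\|_{L^2}^2.
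\]
So solutions are global. The same bound holds uniformly if $S$ is composed with a sharp Fourier truncation, and the truncated solutions converge to $q$ by Gronwall's inequality. A truncated flow rotates the high modes. On the low modes it is a divergence-free ODE conserving $\int q$ and $\int q^2$. Therefore it preserves the stated measures, and so does the limit.
\end{proof}

We write $\PP_\lambda$, $\E_\lambda$, and $\Cov_\lambda$ when referring to the resulting stationary process. Since $d\PP_\lambda/d\PP_0=\exp(\lambda M-\lambda^2L/2)$, any functional $H$ of the trajectory with finite moments obeys
\begin{equation}\label{score}
\tfrac{d}{d\lambda}\E_\lambda H=\Cov_\lambda(H,M).
\end{equation}

For $q$ with law $\PP_\lambda$ and $|\lambda|\leq1$, define
\begin{equation}\label{z}
z(t,x):=q(t,x-6\lambda t)-\lambda,\qtq{so that}q=z^\lambda.
\end{equation}
This process is homogeneous and is periodic white noise at each time. Its spatial average $\bar z$ is conserved and has variance $1/L$. It solves
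\begin{equation}\label{zeq}
\tfrac{d}{dt}z=Az+3\partial S\bigl[(Sz-\bar z)^2\bigr]+6\bigl[\lambda(S^2-1)+\bar zS^2\bigr]z'.
\end{equation}

\section{Invariance of white noise on the line}\label{S:line}

As white noise cannot be squared, the nonlinearity must be averaged in time before it has a meaning; compare \cite[\S7]{KMV}. We measure regularity in time by the increments
\[
\Delta_{s,t}u:=u(t)-e^{(t-s)A}u(s)
\]
and the moduli
\[
\nu_N^K(\sigma):=K\sigma^{1/2}+K\sigma N^{3/2}+K^2\sigma^{3/2}N^{n/2},\qquad K\geq1.
\]

\begin{definition}\label{D:good}
A homogeneous random element $q$ of $C(\R;W)$ is a \emph{white noise solution} of \eqref{eq} if the following hold:

(a) $q(t)$ has law $\mu$ for every $t$.

(b) There is $C$ such that $\|\Delta_{s,t}q_N\|_p\leq Cp^CN^{1/2}\nu_N^1(t-s)$ for all $N\in2^\Z$, $p\geq2$, and $0<t-s\leq1$.

(c) For all such $N,s,t$, with convergence in $\|\cdot\|_2$,
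\[
\Delta_{s,t}q_N=\lim_{\eps\to0}\,3\int_s^te^{(t-r)A}\partial P_N\bigl[(S_\eps q(r))^2\bigr]\,dr.
\]
\end{definition}

For a homogeneous process $u$ on a time interval $I$, set
\[
|u|_p:=\sup_{N}\sup_{t\in I,\,r\in\R}\frac{\|e^{rA}u_N(t)\|_p}{N^{1/2}},\qquad
[u]_{p,K}:=\sup_N\sup_{\substack{s,t\in I\\0<t-s\leq1}}\frac{\|\Delta_{s,t}u_N\|_p}{N^{1/2}\nu_N^K(t-s)}.
\]
The dyadic pieces of the nonlinearity are
\[
\cN_{N_0,N_1,N_2}(u,v):=\int_s^te^{(t-r)A}\partial P_{N_0}\bigl[u_{N_1}(r)v_{N_2}(r)\bigr]\,dr.
\]
One estimate for them will give both existence and uniqueness.

\begin{lemma}\label{L:bilinear}
Let the pair $(u,v)$ be homogeneous, let $\frac1p=\frac1{p_1}+\frac1{p_2}\leq\frac12$, and put
\[
X=|u|_{p_1}|v|_{p_2},\qquad X'=[u]_{p_1,K}|v|_{p_2}+|u|_{p_1}[v]_{p_2,K}.
\]
For $s,t\in I$ with $0<\sigma=t-s\leq1$,
\begin{equation}\label{bilinear}
\sum_{N_1,N_2}\frac{\|\cN_{N_0,N_1,N_2}(u,v)\|_p}{N_0^{1/2}\Lambda_p(N_0,\sigma)}\lesssim\sigma^{1/2}\langle N_0\rangle^{-d/2}X+\sigma\bigl(KX+K^{1/2}X'\bigr).
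\end{equation}
For fixed $N_0,\sigma,K$, the summands are bounded by $X+X'$ times a summable sequence that does not depend on $u,v$.
\end{lemma}

\begin{proof}
Denote a summand by $J$. It vanishes unless the two largest of $N_0,N_1,N_2$ are comparable. From \eqref{loss} and H\"older's inequality,
\begin{equation}\label{trivial}
J\lesssim\sigma\Pi^{1/2}X.
\end{equation}

Suppose now that $N\geq N_*$ and $\Pi\geq N^{-1/3}$. Divide $[s,t]$ into at most $1+\sigma/h$ intervals of length at most
\[
h:=K^{-1}\Pi^{-1/2}N^{\frac16-d}.
\]
On one such interval $[r_0,r_1]$, let $U$ and $V$ be the linear solutions that agree with $u_{N_1}$ and $v_{N_2}$ at time $r_0$. Then
\[
u_{N_1}v_{N_2}=UV+(\Delta_{r_0,r}u_{N_1})\,v_{N_2}+U\,\Delta_{r_0,r}v_{N_2}.
\]
If $\mathcal T$ is the operator of Lemma~\ref{L:resonance}, then
\[
e^{(t-r)A}\partial P_{N_0}[UV]=i\tfrac{d}{dr}\bigl\{e^{(t-r)A}\partial P_{N_0}\mathcal T(U,V)\bigr\},
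\]
so $UV$ contributes only boundary terms. Estimating the other two products directly, we get
\[
J\lesssim(1+\sigma/h)\Pi^{-1/2}N^{-d}X+\sigma\Pi^{1/2}\nu_N^K(h)X'.
\]
Here $h^{-1}\Pi^{-1/2}N^{-d}=KN^{-1/6}$. Moreover, as $d\geq2$ and $N^{-1/3}\leq\Pi\leq N^3$,
\[
\Pi^{1/2}\nu_N^K(h)=K^{\frac12}\Pi^{\frac14}N^{\frac1{12}-\frac d2}+N^{\frac53-d}+K^{\frac12}\Pi^{-\frac14}N^{\frac74-d}\leq3K^{\frac12}N^{-\frac16}.
\]
Combining this with \eqref{trivial}, which alone suffices for the excluded triples, we obtain in all cases
\[
J\lesssim\min\{\sigma\Pi^{\frac12},\Pi^{-\frac12}N^{-d}\}X+\sigma\min\{\Pi^{\frac12},N^{-\frac16}\}\bigl(KX+K^{\frac12}X'\bigr).
\]

Each pair $(N,\Pi)$ arises from $O(1)$ contributing triples. Summed over $\Pi\leq N^3$, the two minima give $O(\sigma^{1/2}N^{-d/2})$ and $O(N^{-1/6}\log2N)$ if $N\geq1$. They give $O(\sigma N^{3/2})$ and $O(N^{3/2})$ if $N<1$. Summing over $N\geq N_0$ finishes the proof.
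\end{proof}

Suppose a homogeneous process satisfies (a) and (b). The operator $S_\eps$ does not increase $|\cdot|_p$ or $[\,\cdot\,]_{p,K}$, and it converges to the identity on each dyadic piece. By Lemma~\ref{L:bilinear} and dominated convergence, the limit in (c) therefore exists, and (c) is equivalent to
\begin{equation}\label{series}
\Delta_{s,t}q_{N_0}=3\sum_{N_1,N_2}\cN_{N_0,N_1,N_2}(q,q).
\end{equation}
Similarly, \eqref{zeq} and \eqref{gauss} give
\begin{equation}\label{zseries}
\Delta_{s,t}z_{N_0}=3S\sum_{N_1,N_2}\cN_{N_0,N_1,N_2}(Sz,Sz)+\mathcal E,\qquad\|\mathcal E\|_p\lesssim p\,(t-s)N_0^{3/2}.
\end{equation}
For fixed $N_0$, we also have $\|\mathcal E\|_2\to0$ as $\eps\to0$ and $L\to\infty$.

\begin{lemma}\label{L:apriori}
Let $u$ be a white noise solution or one of the processes \eqref{z}. Then
\[
|u|_p+[u]_{p,\sqrt p}\lesssim\sqrt p\qtq{for all}p\geq2,
\]
with a constant depending only on $\omega$.
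\end{lemma}

\begin{proof}
The bound on $|u|_p$ is \eqref{gauss}. Let $K=\sqrt p$ and $Z_p=K^{-1}[u]_{p,K}$. We first note that $Z_p$ grows at most polynomially in $p$. For a white noise solution, this is (b). For $z$, it follows from Duhamel's formula, because $\|(Sz-\bar z)^2\|_p\lesssim_\eps p$ and the kernel of $e^{rA}\partial P_NS$ has $L^1$ norm $O_\eps(N^{1/2})$ for $|r|\leq1$.

Increments of length $\sigma\geq K^{-2}$ contribute $O(1)$ to $Z_p$, since then $\nu_N^K(\sigma)\geq1$. For $\sigma\leq K^{-2}$,
\[
\Lambda_p(N,\sigma)\sigma^{1/2}\langle N\rangle^{-d/2}+\sigma N\lesssim K^{-1}\nu_N^K(\sigma)\qtq{and}\Lambda_p(N,\sigma)\sigma\lesssim K^{-2}\nu_N^K(\sigma).
\]
Apply \eqref{bilinear} with $p_1=p_2=2p$ to \eqref{series} or \eqref{zseries}. As $X\lesssim K^2$ and $X'\lesssim K^2Z_{2p}$, we find
\[
Z_p\leq C+Cp^{-1/4}Z_{2p}.
\]
After $j$ iterations, the coefficient of $Z_{2^jp}$ is at most $C^j2^{-j(j-1)/8}$. This is summable in $j$ and overwhelms polynomial growth. Thus $Z_p\lesssim1$.
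\end{proof}

\begin{proposition}[Uniqueness]\label{P:unique}
Let $q$ and $\tilde q$ be white noise solutions such that the pair $(q,\tilde q)$ is homogeneous. If $q(0)=\tilde q(0)$, then $q=\tilde q$ almost surely.
\end{proposition}

\begin{proof}
Let $w=q-\tilde q$, let $p$ be a large integer, and set $K=\sqrt p$ and $\frac1r=\frac12-\frac1p$. We work on an interval $I$ of length $c/p$, where $c>0$ is a small constant, and write $y=|w|_2$ and $y'=[w]_{2,K}$.

If a random variable obeys $\|G\|_4\lesssim1$, then interpolation gives
\[
\|G\|_r\lesssim\|G\|_2^{1-4/p}\lesssim\|G\|_2+e^{-p}.
\]
Lemma~\ref{L:apriori} shows $|w|_4+[w]_{4,K}\lesssim1$. Hence $|w|_r\lesssim y+e^{-p}$ and $[w]_{r,K}\lesssim y'+e^{-p}$. Now apply \eqref{bilinear} in $\|\cdot\|_2$ to $\cN(q,w)+\cN(w,\tilde q)$, placing $q,\tilde q$ in $L^p(d\PP)$ and $w$ in $L^r(d\PP)$. Since $\sigma=t-s\leq K^{-2}$, this yields
\[
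N^{-1/2}\|\Delta_{s,t}w_N\|_2\lesssim K\sigma^{1/2}\bigl(y+K^{-1/2}y'+e^{-p}\bigr).
\]
For $p$ large, it follows first that $y'\lesssim y+e^{-p}$. Then, as $K\sigma^{1/2}\leq\sqrt c$ and $e^{tA}$ is an isometry for $\|\cdot\|_2$, choosing $c$ small gives
\[
y\leq2\sup_NN^{-1/2}\|w_N(t_0)\|_2+e^{-p}
\]
for either endpoint $t_0$ of $I$. Iterating $p$ times in each direction, we obtain $|w|_2\leq(2/e)^p$ on $[-c,c]$. Sending $p\to\infty$ shows that all $w_N$ vanish there. So does $w$, since $\sum_Nq_N(t)$ converges to $q(t)$ in $L^2(d\PP;W)$, and likewise for $\tilde q$. We then repeat the argument on successive intervals.
\end{proof}

\begin{theorem}\label{T:flow}
White noise solutions of \eqref{eq} exist and all have the same law. There are measurable maps $\Phi(t):W\to W$ such that each of them satisfies $q(t)=\Phi(t)q(0)$ almost surely. The operators $U(t)f=f\circ\Phi(t)$ form a strongly continuous unitary group on $L^2(d\mu)$ that commutes with translations.

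For each $|\lambda|\leq1$, the processes \eqref{z} converge in law in $C(\R;W)$ to the white noise solution as $\eps\to0$ and $L\to\infty$.
\end{theorem}

\begin{proof}
By Lemma~\ref{L:apriori} and \eqref{gauss}, for $|t-s|\leq1$,
\[
\|z_N(t)-z_N(s)\|_p\lesssim_pN^{1/2}\min\{1,|t-s|^{1/2}\langle N\rangle^n\}.
\]
Minkowski's inequality then gives
\[
\bigl\|\|z(t)-z(s)\|_W\bigr\|_p\lesssim\sum_N\langle N\rangle^{-1}\|z_N(t)-z_N(s)\|_p\lesssim_p|t-s|^{\frac1{8n}}.
\]
As the one-time laws converge to $\mu$, Kolmogorov's criterion provides tightness. Any limit point is homogeneous and satisfies (a), as well as (b) by Fatou's lemma. The value of each $\cN_{N_0,N_1,N_2}(q,q)$ at $x=0$ is a continuous functional on $C(\R;W)$, and the series in \eqref{zseries} has uniformly small tails. Thus the limit satisfies \eqref{series} and is a white noise solution.

Next we use the coupling of Yamada and Watanabe \cite{YW}. Given two white noise solutions, realize them with the same initial data and conditionally independently given these data. By uniqueness of disintegrations, the pair is homogeneous. Proposition~\ref{P:unique} shows that the two coincide, so both conditional laws are the same point mass. This proves uniqueness in law, defines $\Phi$, and gives the asserted convergence.

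Shifts of a white noise solution in time or space are again white noise solutions. This yields the group law and commutation with translations. Unitarity follows from (a), and strong continuity from the continuity of paths.
\end{proof}

\section{One-sided propagation}\label{S:onesided}

We return to the mollified flow. Until Proposition~\ref{P:boost}, $q$ has law $\PP_\lambda$ with $|\lambda|\leq1$. We fix $0<\delta<1$, take $T$ large, and consider lengths
\[
b\geq T^{1+\delta}.
\]
Implicit constants are independent of $T,b,\eps,L,\lambda$ unless stated otherwise. All probabilistic statements are made for $L$ sufficiently large. The threshold for $L$ may depend on $\eps,T,b$, the exponents, and the test functions involved. It does not depend on $\lambda$, nor on the length $R$ and function $F$ appearing below.

The difference of two solutions of \eqref{moll} obeys an equation of the form
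\begin{equation}\label{lin}
\tfrac{d}{dt}v=Av+\partial S(aSv),
\end{equation}
where $a(t)$ is smooth, periodic, and continuous in $t$. We study this equation on the whole line. The operators $S$ and $e^{tA}\partial^jS$ are convolutions with Schwartz functions. Hence Picard iteration gives a Schwartz solution for data $v(s)\in C_c^\infty$, $|s|\leq T$, and
\begin{equation}\label{crude}
\|\langle x\rangle^jv(T)\|_{L^2}\leq C\exp\Bigl(C\int_{-T}^T\|a(t)\|_{L^\infty}\,dt\Bigr),\qquad C=C(j,\eps,T,v(s)).
\end{equation}

On the right there is a far better bound, which is uniform in $\eps$. Let $\beta_j=\beta(\cdot-j)$ be a smooth partition of unity with $\beta\in C_c^\infty((-1,1))$. Put $\eta=\delta/20$ and
\[
\Gamma(t):=1+\sup_{j\in\Z}\,\langle j\rangle^{-\eta}\|\beta_ja(t)\|_{H^{-1}}.
\]

\begin{lemma}\label{L:Kato}
The solution just described satisfies
\[
\|e^{x/2}v(T)\|_{L^2(0,\infty)}\lesssim\exp\Bigl(CT^{\delta/2}\int_{-T}^T\Gamma(t)^5\,dt\Bigr)\|e^xv(s)\|_{L^2}.
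\]
\end{lemma}

\begin{proof}
For $s\leq t\leq T$, define
\[
\rho(t,x)=x-\tfrac{t-s}{4T}\langle x\rangle\qtq{and}u=e^\rho v.
\]
Then $\frac12\leq\rho'\leq\frac32$ and the higher spatial derivatives of $\rho$ are uniformly bounded. For $\kappa\geq0$, the real part of $i\omega(\xi+i\kappa)$ is bounded above on $\R$. So the forward Picard iteration also converges in every space $e^{-\kappa x}H^j$, which justifies the following computations.

Write $n=2m+1$. The leading term of $e^\rho Ae^{-\rho}$ is a positive multiple of $(-1)^m(\partial-\rho')^n$, and
\[
\bigl\langle u,(-1)^m(\partial-\rho')^nu\bigr\rangle=-n\int\rho'\,|\partial^mu|^2\,dx+O\bigl(\|u\|_{H^m}\|u\|_{H^{m-1}}\bigr).
\]
The other terms of $A$ contribute errors of the same type. As $m\geq2$, we obtain
\begin{equation}\label{energy}
\tfrac12\tfrac{d}{dt}\|u\|_{L^2}^2\leq-c\|u\|_{H^2}^2+\int\Bigl(C-\frac{\langle x\rangle}{4T}\Bigr)u^2\,dx+|\langle a,u_1u_2\rangle|,
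\end{equation}
where $u_1=e^\rho Se^{-\rho}u$ and $u_2=e^{-\rho}Se^\rho(u'+\rho'u)$.

The operators $e^{\pm\rho}Se^{\mp\rho}$ are bounded on $H^1$ and on $\langle x\rangle^{-\eta}H^1$, uniformly in $\eps$. Indeed, $S$ is a Gaussian average of translations, and the functions $x\mapsto e^{\pm[\rho(x)-\rho(x-y)]}$ have $C^1$ norm $O(e^{2|y|})$. Localizing with $\beta_j$, using that $H^1$ is an algebra, and then integrating by parts, we get
\[
|\langle a,u_1u_2\rangle|\lesssim\Gamma\|\langle x\rangle^\eta u\|_{H^1}\|u\|_{H^2}\lesssim\Gamma\|\langle x\rangle^{2\eta}u\|_{L^2}^{1/2}\|u\|_{H^2}^{3/2}.
\]
Two applications of Young's inequality now bound the right side of \eqref{energy} by
\[
\int\Bigl(C\Gamma^4\langle x\rangle^{4\eta}-\frac{\langle x\rangle}{4T}\Bigr)u^2\,dx\lesssim\bigl(\Gamma^4T^{4\eta}\bigr)^{\frac1{1-4\eta}}\|u\|_{L^2}^2\leq T^{\delta/2}\Gamma^5\|u\|_{L^2}^2.
\]
The lemma follows from Gronwall's inequality, since $\rho(T,x)\geq(x-1)/2$ for $x\geq0$.
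\end{proof}

Fix a smooth function $\theta$ with $\theta(x)+\theta(-x)=1$ and $\theta=1$ on $[1,\infty)$. The mass that crosses the origin from left to right during $[-T,T]$ is
\begin{equation}\label{flux}
Y=Y_\theta:=-\int_{-T}^T\langle q,A\theta\rangle+3\bigl\langle(Sq)^2,S\theta'\bigr\rangle\,dt.
\end{equation}
It is invariant under \eqref{reversal}. If $\theta$ is replaced by some $\varphi\in C_c^\infty$, then \eqref{moll} shows that $Y_\varphi=\langle q(T)-q(-T),\varphi\rangle$.

\begin{definition}
A \emph{measurement at scale $b$} is either the flux $Y$ or a random variable $\langle q(s),\varphi\rangle$ with $|s|\leq T$, $\varphi\in C_c^\infty$ supported in $[-b,b]$, and $\|\varphi'\|_{L^2}\leq b$.
\end{definition}

\begin{proposition}\label{P:causal}
Let $\ell$ be a measurement at scale $b$ and let $8b\leq R\leq2L/3$. Let $q^\sharp$ be the solution of \eqref{moll} obtained by independently resampling $q(T)$ on the arc $[R,2L/3]$ of $\R/L\Z$. Then for every $k$,
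\[
\PP\bigl\{|\ell(q)-\ell(q^\sharp)|>R^{-k}\bigr\}\lesssim_kR^{-k}.
\]
The same holds if instead $q(-T)$ is resampled on $[-2L/3,-R]$.
\end{proposition}

\begin{proof}
By \eqref{reversal}, it suffices to prove the first claim. Both $q$ and $q^\sharp$ have law $\PP_\lambda$. Their difference $w$ solves \eqref{lin} with $a=3S(q+q^\sharp)$. If $\psi$ is a Schwartz solution of
\[
\tfrac{d}{dt}\psi=A\psi+S(aS\psi')+\Psi,
\]
then $\frac{d}{dt}\langle w,\psi\rangle=\langle w,\Psi\rangle$.

When $\ell=\langle q(s),\varphi\rangle$, take $\Psi=0$, $\psi(s)=\varphi$, and $v=\psi'$. When $\ell=Y$, take $\Psi=-A\theta-S(aS\theta')$, $s=-T$, $\psi(s)=0$, and $v=\psi'-\theta'$. In both cases $v$ solves \eqref{lin}, agrees with $\psi'$ for $|x|>1$, and satisfies $\|e^xv(s)\|_{L^2}\lesssim be^b$. Moreover,
\[
\ell(q)-\ell(q^\sharp)=\langle w(T),\psi(T)\rangle.
\]
The distribution $w(T)$ vanishes on $(-L/3,R)$. Recovering $\psi$ on each side by integrating $v$ from $\pm\infty$, we deduce that for any $j\geq3$,
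\begin{equation}\label{twotails}
|\ell(q)-\ell(q^\sharp)|\lesssim_j\|w(T)\|_W\Bigl(e^{-R/3}\|e^{x/2}v(T)\|_{L^2(0,\infty)}+L^{3-j}\|\langle x\rangle^jv(T)\|_{L^2}\Bigr).
\end{equation}

All moments of $\|w(T)\|_W$ are uniformly bounded. So are those of $\Gamma(t)$, as one sees by replacing the supremum in its definition with an $\ell^p$ norm, $p>1/\eta$. Since $R\geq T^{1+\delta}$, Markov's inequality with a high power gives
\[
\PP\Bigl\{CT^{\delta/2}\int_{-T}^T\Gamma^5\,dt>R/8\Bigr\}\lesssim_kR^{-k}.
\]
Off this event, Lemma~\ref{L:Kato} bounds the first term in the parentheses in \eqref{twotails} by $O(Re^{-R/12})$. This is acceptable.

The second term accounts for waves that wrap around the torus. On a unit interval, $\sup|Sq|$ has Gaussian tails uniformly in $L$. Hence $\E\exp(C\|a(t)\|_{L^\infty})\lesssim_{C,\eps}L$ for every $C$. By \eqref{crude} and Jensen's inequality, the contribution of this term has expectation at most $C(j,\eps,T,\ell)L^{4-j}$. For $j=2k+5$ and $L$ large, this is less than $L^{-2k}$. Markov's inequality completes the proof.
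\end{proof}

\section{The response to a Galilean boost}\label{S:boost}

The mass $M$ in \eqref{score} has variance $L$. We now replace it by a quantity whose variance is $O(b)$. Choose $\chi\in C_c^\infty((-16,16))$ with $\chi=1$ on $[-8,8]$, let $\chi_b(x)=\chi(x/b)$, and define
\begin{equation}\label{Mb}
M_b:=\langle q(T),\theta\chi_b\rangle+\langle q(-T),(1-\theta)\chi_b\rangle-Y.
\end{equation}
Each of these three terms is a measurement at scale $16b$.

Let $\vec\ell=(\ell_1,\dots,\ell_J)$ be measurements at scale $b$. Let $H=F(\vec\ell)$, where $F\in C^1$ and both $F$ and $\nabla F$ have polynomial growth. We write
\[
H^*:=\sup_{|y|\leq1}\bigl(|F|+|\nabla F|\bigr)(\vec\ell+y).
\]

\begin{lemma}\label{L:mass}
For every $1<p<\infty$ and every $k$,
\[
\bigl|\tfrac{d}{d\lambda}\E_\lambda H-\Cov_\lambda(H,M_b)\bigr|\lesssim_{p,k,J}b^{-k}\|H^*\|_p.
\]
\end{lemma}

\begin{proof}
Let $\zeta(x)=\theta(6x/L-3)$, which passes from $0$ to $1$ on $[L/3,2L/3]$. Put
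\[
\Theta_+=\theta-\zeta\qtq{and}\Theta_-=\zeta(\cdot+L)-\theta.
\]
The $L$-periodization of $\Theta_++\Theta_-$ is $1$, so $M=\langle q(-T),\Theta_++\Theta_-\rangle$. Also, $\langle q(T)-q(-T),\Theta_+\rangle=Y-Y_\zeta$. Thus for $L>48b$,
\begin{equation}\label{reroute}
M-M_b=\langle q(T),\Theta_+(1-\chi_b)\rangle+\langle q(-T),\Theta_-(1-\chi_b)\rangle+Y_\zeta.
\end{equation}
By \eqref{score}, we must bound the covariance of $H$ with these three terms.

At each time, the integrand defining $Y_\zeta$ is a Gaussian polynomial of degree two with variance $O_\eps(1/L)$. So every $L^r(d\PP)$ norm of $Y_\zeta-\E_\lambda Y_\zeta$ tends to zero as $L\to\infty$. This settles the last term.

Next, expand $1-\chi_b=\sum_{i\geq0}(\chi_{2^{i+1}b}-\chi_{2^ib})$. The first term in \eqref{reroute}, once centered, becomes a finite sum of Gaussian variables $Z_R$ indexed by $R=2^{i+3}b\leq2L/3$. Each $Z_R$ has variance $O(R)$ and depends only on $q(T)$ in $[R,2L/3]$. It is therefore independent of the solution $q^\sharp$ of Proposition~\ref{P:causal}, and
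\[
\Cov_\lambda(H,Z_R)=\E\bigl\{[H(q)-H(q^\sharp)]Z_R\bigr\}.
\]
For any $j\geq1$, that proposition gives $|H(q)-H(q^\sharp)|\lesssim R^{-j}H^*$ outside an event of probability $O(R^{-j})$. On this event, we use H\"older's inequality and $\|H(q^\sharp)\|_p=\|H\|_p$. Taking $j$ large yields
\[
|\Cov_\lambda(H,Z_R)|\lesssim R^{-k}\|H^*\|_p,
\]
which can be summed over $R$. The second term in \eqref{reroute} is treated in the same way, resampling at time $-T$.
\end{proof}

Lemma~\ref{L:mass} is of no use without a bound on the flux. Estimating \eqref{flux} directly gives fluctuations of size $O_\eps(T)$, which is far too large. However, the lemma applies to functions of $Y$ itself, and this produces a differential inequality in $\lambda$.

\begin{lemma}\label{L:flux}
For $|\lambda|\leq\frac12$ and every $p<\infty$, we have $\|Y-\E_\lambda Y\|_p\lesssim_pb^{1/2}$.
\end{lemma}

\begin{proof}
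From \eqref{flux},
\begin{equation}\label{meanflux}
\bar Y(\lambda):=\E_\lambda Y=-2T\bigl(\omega'(0)\lambda+3\lambda^2+c_{\eps,L}\bigr),
\end{equation}
where $c_{\eps,L}$ does not depend on $\lambda$. Fix an integer $p\geq2$, and let $X=(Y-\bar Y(\lambda))_+$ and $y(\lambda)=\E_\lambda X^p$. The first two terms in \eqref{Mb} are each Gaussian with variance $O(b)$, so
\[
\Cov_\lambda(X^p,M_b)\leq-\|X\|_{p+1}^{p+1}+Cb^{1/2}\|X\|_{p+1}^p.
\]
Apply Lemma~\ref{L:mass} with exponent $\frac{p+1}p$, and include the term that comes from differentiating $\bar Y$. For $|\lambda|\leq1$, this gives
\begin{align*}
\tfrac{dy}{d\lambda}&\leq-\|X\|_{p+1}^{p+1}+Cb^{1/2}\|X\|_{p+1}^p+CT\|X\|_{p+1}^{p-1}+C\bigl(1+\|X\|_{p+1}\bigr)^p\\
&\leq-\tfrac12y^{1+\frac1p}+Cb^{\frac{p+1}2}.
\end{align*}
Thus $\frac{d}{d\lambda}y^{-1/p}\geq\frac1{4p}$ whenever $y$ exceeds a suitable multiple of $b^{p/2}$. If $y$ exceeds this level at some $\lambda\geq-\frac12$, then it does so throughout $[-1,\lambda]$, and integration gives $y(\lambda)\leq(8p)^p$. In either case, $y(\lambda)\lesssim b^{p/2}$.

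The negative part of $Y-\bar Y$ obeys the same differential inequality with the direction of $\lambda$ reversed. It is therefore bounded in the same way for $\lambda\leq\frac12$.
\end{proof}

We can now pass to the limit, where changing $\lambda$ is exactly a Galilean boost.

\begin{proposition}\label{P:boost}
Let $q$ be the white noise solution of \eqref{eq}, and let $f_1,\dots,f_J$ be local observables. For all $k\geq0$ and $\delta>0$,
\[
\biggl|\frac{d^k}{d\lambda^k}\bigg|_{\lambda=0}\E\prod_{j=1}^J(\tau_{x_j}f_j)\bigl(q^\lambda(t_j)\bigr)\biggr|\lesssim T^{\frac k2+\delta},
\]
uniformly for $T\geq1$ and $|t_j|,|x_j|\leq T$.
\end{proposition}

\begin{proof}
Let $G(q)=\prod_j(\tau_{x_j}f_j)(q(t_j))$ and $u(\lambda)=\E G(q^\lambda)$. Differentiating \eqref{boost} directly gives
\begin{equation}\label{naive}
|u^{(i)}(\lambda)|\lesssim_iT^i\qtq{for}|\lambda|\leq1.
\end{equation}
So we may assume that $T$ is large and $k\geq1$. Put $b=T^{1+\delta}$ and $b_i=16^ib$.

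We first work with the mollified flow, for which $G$ is a function of measurements at scale $b$. Let $e_i(\lambda)=\E_\lambda M_{b_i}$, and define
\[
H_0=G,\qquad H_{i+1}=\bigl(M_{b_i}-e_i(\lambda)\bigr)H_i+\partial_\lambda H_i,\qquad u_i(\lambda)=\E_\lambda H_i.
\]
Here $H_i$ is a function of $\lambda$ and of measurements at scale $b_i$, and $\partial_\lambda$ acts on the explicit dependence on $\lambda$.

By \eqref{meanflux}, each $e_j$ is a quadratic polynomial whose first two derivatives are $O(b)$ and $O(T)$. Assign the weights $1,2,3$ to $M_{b_j}-e_j$, $\partial_\lambda e_j$, and $\partial_\lambda^2e_j$, respectively. By induction, $H_i$ is $G$ times a fixed polynomial in these quantities, homogeneous of weight $i$. Lemma~\ref{L:flux} then shows that $\|H_i^*\|_2\lesssim b^{i/2}$ for $|\lambda|\leq\frac12$ and $i\leq k$. Hence Lemma~\ref{L:mass} gives, for every $j$,
\[
|u_k|\lesssim b^{k/2}\qtq{and}\tfrac{d}{d\lambda}u_i=u_{i+1}+O_j(T^{-j})\quad\text{for }i<k.
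\]
Let $\nabla_h$ denote the forward difference in $\lambda$ with step $h=T^{-k-1}$. Integrating these relations $k$ times, we obtain
\[
|\nabla_h^ku_0(0)|\lesssim h^kb^{k/2}+T^{-j}.
\]

Now send $\eps\to0$, with $L\to\infty$ fast enough for the preceding estimates to apply. By \eqref{z}, Theorem~\ref{T:flow}, and uniform integrability, $u_0(\lambda)=\E G(z^\lambda)$ converges to $u(\lambda)$ for each $|\lambda|\leq1$. So $u$ obeys the same bound. Using \eqref{naive} and choosing $j=k(k+1)$, we conclude that
\[
|u^{(k)}(0)|\lesssim h^{-k}|\nabla_h^ku(0)|+hT^{k+1}\lesssim b^{k/2}.
\]
As $\delta$ was arbitrary, this proves the proposition.
\end{proof}

\section{Mixing of white noise on the line}\label{S:mixing}

Throughout this section, $q$ is the white noise solution of \eqref{eq}. We begin with the decay of correlations.

\begin{theorem}\label{T:decay}
Given local observables $f$ and $g$, let
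\[
C_{f,g}(t,x):=\Cov\bigl(f(q(0)),\,(\tau_xg)(q(t))\bigr).
\]
For every integer $k\geq0$ and every $\delta>0$,
\[
\sup_{|x|\leq|t|}|\partial_x^kC_{f,g}(t,x)|\lesssim_{f,g,k,\delta}|t|^{-\frac{k+1}2+\delta}\qtq{for}|t|\geq1.
\]
\end{theorem}

\begin{proof}
We may assume that $|t|$ is large and $\delta<\frac12$. We first show by induction on $k$ that
\begin{equation}\label{flat}
\sup_{|x|\leq2|t|}|\partial_x^kC_{f,g}(t,x)|\lesssim|t|^{-\frac k2+\delta}
\end{equation}
for all local observables $f,g$. This is trivial for $k=0$. By \eqref{boost},
\begin{multline*}
\frac{d^k}{d\lambda^k}\bigg|_{\lambda=0}\E\bigl\{f(q^\lambda(0))\,(\tau_xg)(q^\lambda(t))\bigr\}\\
=\sum_{i+j+l=k}\frac{k!\,(6t)^l}{i!\,j!\,l!}\,\partial_x^l\E\bigl\{(B^if)(q(0))\,(\tau_xB^jg)(q(t))\bigr\}.
\end{multline*}
The left side is $O(|t|^{k/2+\delta})$ by Proposition~\ref{P:boost}. The terms with $l=0$ are bounded. When $l\geq1$, the expectation may be replaced by a covariance, since the means do not depend on $x$. So the terms with $1\leq l<k$ are $O(|t|^{l/2+\delta})$ by induction. The remaining term is $(6t)^k\partial_x^kC_{f,g}$, and \eqref{flat} follows.

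Next, let $\alpha=\delta/(k+1)$ and $r=|t|^{\frac12-\alpha}$, and choose an integer $J\geq2/\alpha$. Take $\kappa\in C_c^\infty((-1,1))$ with integral one and vanishing moments of orders $1,\dots,J-1$. Put $\kappa_r(x)=r^{-1}\kappa(x/r)$. For $|x|\leq|t|$, Taylor's formula and \eqref{flat} give
\[
\bigl|\partial_x^kC_{f,g}-\kappa_r*\kappa_r*\partial_x^kC_{f,g}\bigr|\lesssim r^J|t|^{-\frac{k+J}2+\delta}\leq|t|^{-\frac{k+1}2}.
\]
On the other hand, by homogeneity,
\[
\kappa_r*\kappa_r*\partial_x^kC_{f,g}=\Cov\Bigl(\int\kappa_r(y)(\tau_yf)(q(0))\,dy,\ \int\kappa_r^{(k)}(y)(\tau_{x-y}g)(q(t))\,dy\Bigr).
\]
By Cauchy--Schwarz and \eqref{static}, this is $O(r^{-k-1})$, which is the claimed bound.
\end{proof}

\begin{corollary}[Absolutely continuous spectrum]\label{C:ac}
The group $U(t)$ has purely absolutely continuous spectrum on the orthogonal complement of the constants. In particular, for all $f,g\in L^2(d\mu)$,
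\[
\E\bigl\{f(q(0))g(q(t))\bigr\}\longrightarrow\int f\,d\mu\int g\,d\mu\qtq{as}t\to\pm\infty.
\]
\end{corollary}

\begin{proof}
For a local observable $g$, the autocorrelation function of $Dg$ is $-\partial_x^2C_{g,g}(t,0)$. It is integrable in $t$ by Theorem~\ref{T:decay}, so the spectral measure of $Dg$ has a continuous density.

If $f$ is orthogonal to every such $Dg$, then $\int f\,\tau_xg\,d\mu$ is independent of $x$ for every local $g$. So $f$ is translation invariant, and hence constant. Thus the vectors $Dg$ span a dense subspace of the complement of the constants. The last claim follows from the Riemann--Lebesgue lemma.
\end{proof}

Taking $f$ to be a probability density, we see that every initial law that is absolutely continuous with respect to $\mu$ relaxes to white noise. By the Cameron--Martin theorem, this includes white noise plus any function in $L^2(\R)$, however large.

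\begin{corollary}[Mixing of all orders]\label{C:all}
For $f_1,\dots,f_J\in L^\infty(d\mu)$,
\[
\E\prod_{j=1}^Jf_j(q(t_j))\longrightarrow\prod_{j=1}^J\int f_j\,d\mu\qtq{as}\min_{i\neq j}|t_i-t_j|\to\infty.
\]
\end{corollary}

\begin{proof}
All marginals of $(q(t_1),\dots,q(t_J))$ equal $\mu$. So these laws are tight, and by approximation in $L^1(d\mu)$ it suffices to show that every limit point $\pi$ equals $\mu^{\otimes J}$. We argue by induction on $J$, the case $J=1$ being trivial. By stationarity and after passing to a subsequence, we may assume that $0=t_1<\dots<t_J=T$ and that $t_j/T\to a_j$.

Apply Proposition~\ref{P:boost} with $k=1$ to local observables $f_j$, divide by $6T$, and pass to the limit. This gives
\[
\sum_ja_j\int(Df_j)(q_j)\prod_{i\neq j}f_i(q_i)\,d\pi=0.
\]
Replacing each $f_j$ by $\tau_{a_jy}f_j$, we see that
\begin{equation}\label{shear}
\int\prod_{a_j=0}f_j(q_j)\prod_{a_j>0}(\tau_{a_jy}f_j)(q_j)\,d\pi
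\end{equation}
does not depend on $y$.

Both groups of indices are nonempty, because $a_1=0$ and $a_J=1$. By induction, the variables within each group are independent under $\pi$. As a process in $y$, the second product therefore has constant mean, constant variance, and finite range of dependence. Its average over $[0,R]$ converges in $L^2(d\pi)$ to $\prod_{a_j>0}\int f_j\,d\mu$ as $R\to\infty$. Hence \eqref{shear} equals $\prod_j\int f_j\,d\mu$. Setting $y=0$ shows that $\pi=\mu^{\otimes J}$.
\end{proof}

We do not claim that the exponent in Theorem~\ref{T:decay} is optimal. Our argument shows that correlations spread at least diffusively. It does not decide whether \eqref{eq} possesses further extensive, nonlocal conserved quantities that could carry mass ballistically. If it does not, then nonlinear fluctuating hydrodynamics \cite{Spohn} suggests the Kardar--Parisi--Zhang exponent, because the mean flux \eqref{meanflux} is quadratic in the density.

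\begin{conjecture}
For the white noise solution of \eqref{Kaw} and every $\varphi\in C_c^\infty(\R)$ with $\int\varphi\neq0$, the correlation $\E\{\langle q(0),\varphi\rangle\langle q(t),\varphi\rangle\}$ is of exact order $t^{-2/3}$ as $t\to\infty$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{BIT} A. Babin, A. Ilyin, and E. Titi, \emph{On the regularization mechanism for the periodic Korteweg--de Vries equation.} Comm. Pure Appl. Math. \textbf{64} (2011), 591--648.

\bibitem{BCS} M. Bal\'azs, E. Cator, and T. Sepp\"al\"ainen, \emph{Cube root fluctuations for the corner growth model associated to the exclusion process.} Electron. J. Probab. \textbf{11} (2006), 1094--1132.

\bibitem{Bourgain} J. Bourgain, \emph{Invariant measures for NLS in infinite volume.} Comm. Math. Phys. \textbf{210} (2000), 605--620.

\bibitem{BS} B. Bringmann and G. Staffilani, \emph{Invariant Gibbs measures for the one-dimensional quintic nonlinear Schr\"odinger equation in infinite volume.} arXiv:2505.22478.

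\bibitem{EJS} E. Emrah, C. Janjigian, and T. Sepp\"al\"ainen, \emph{Right-tail moderate deviations in the exponential last-passage percolation.} arXiv:2004.04285.

\bibitem{FKV} J. Forlano, R. Killip, and M. Visan, \emph{Invariant measures for mKdV and KdV in infinite volume.} arXiv:2401.04292.

\bibitem{Gubinelli} M. Gubinelli, \emph{Rough solutions for the periodic Korteweg--de Vries equation.} Commun. Pure Appl. Anal. \textbf{11} (2012), 709--733.

\bibitem{HS} J. K. Hunter and J. Scheurle, \emph{Existence of perturbed solitary wave solutions to a model equation for water waves.} Phys. D \textbf{32} (1988), 253--268.

\bibitem{JNW} C. D. J\"akel, H. Narnhofer, and W. F. Wreszinski, \emph{On the mixing property for a class of states of relativistic quantum fields.} J. Math. Phys. \textbf{51} (2010); arXiv:1005.4235.

\bibitem{JP} V. Jak\v si\'c and C.-A. Pillet, \emph{Ergodic properties of classical dissipative systems I.} Acta Math. \textbf{181} (1998), 245--282.

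\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation.} Studies in Applied Mathematics, Academic Press, 1983, 93--128.

\bibitem{Kawahara} T. Kawahara, \emph{Oscillatory solitary waves in dispersive media.} J. Phys. Soc. Japan \textbf{33} (1972), 260--264.

\bibitem{KMV} R. Killip, J. Murphy, and M. Visan, \emph{Invariance of white noise for KdV on the line.} Invent. Math. \textbf{222} (2020), 203--282.

\bibitem{LL} O. E. Lanford and J. L. Lebowitz, \emph{Time evolution and ergodic properties of harmonic systems.} Lecture Notes in Physics \textbf{38}, Springer, 1975, 144--177.

\bibitem{McKean} H. P. McKean, \emph{Statistical mechanics of nonlinear wave equations. 3. Metric transitivity for hyperbolic sine-Gordon.} J. Stat. Phys. \textbf{79} (1995), 731--737.

\bibitem{NT} H. Narnhofer and W. Thirring, \emph{Galilei-invariant quantum field theories with pair interaction: a review.} Internat. J. Modern Phys. A \textbf{6} (1991), 2937--2970.

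\bibitem{Oh} T. Oh, \emph{Invariance of the white noise for KdV.} Comm. Math. Phys. \textbf{292} (2009), 217--236.

\bibitem{QV} J. Quastel and B. Valk\'o, \emph{KdV preserves white noise.} Comm. Math. Phys. \textbf{277} (2008), 707--714.

\bibitem{Spohn} H. Spohn, \emph{Nonlinear fluctuating hydrodynamics for anharmonic chains.} J. Stat. Phys. \textbf{154} (2014), 1191--1227.

\bibitem{Vasicek} J. Va\v s\'\i\v cek, \emph{Symmetries and conservation laws for a generalization of Kawahara equation.} arXiv:1810.02863.

\bibitem{YW} T. Yamada and S. Watanabe, \emph{On the uniqueness of solutions of stochastic differential equations.} J. Math. Kyoto Univ. \textbf{11} (1971), 155--167.

\bibitem{Yudovich} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid.} Zh. Vychisl. Mat. i Mat. Fiz. \textbf{3} (1963), 1032--1066.

\bibitem{ZL} L. Zhang and B. Liu, \emph{Mixing of the white noise KdV flow on the line.} arXiv:2612.17147.

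\end{thebibliography}

\end{document}
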